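\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hex}{\mathbb{H}}
\newcommand{\Tri}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The scaling limit of supercritical self-avoiding walk and of interacting spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
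\maketitle

\begin{abstract}
We prove that infinite-volume self-avoiding walk on the hexagonal lattice, at every fugacity above the critical one, converges to space-filling $\SLE_8$ up to a linear map of the plane. The map is deterministic on ergodic components, and the walk is parametrized by its number of steps. This is a whole-plane form of a conjecture of S.~Smirnov~\cite{Smi}. The proof represents the walk exactly as the Peano curve of a weighted spanning tree on a random planar graph. The same method identifies the scaling limit of spanning trees of $\Z^2$ with a finite-range interaction of arbitrary strength.
\end{abstract}

\section{Introduction}\label{Sect1}

Proofs that a planar lattice path converges to the Schramm-Loewner evolution usually begin with an exact identity. For loop-erased walk and the uniform spanning tree, the identities involve simple random walk, whose hitting probabilities must then be compared with those of Brownian motion. In this way Lawler, Schramm and Werner~\cite{LSW} obtained $\SLE_2$ and $\SLE_8$, and Kozdron and Lawler~\cite{KL} obtained the limit of Fomin's determinant and the crossing exponents. These limits are expected to be universal, and so to describe models that have no apparent relation to random walk.

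The principal example is the supercritical self-avoiding walk, or dense polymer. Duplantier and Saleur~\cite{DS} predicted its exponents, and Smirnov~\cite[Conjecture~3]{Smi} conjectured that on the hexagonal lattice it converges to $\SLE_8$. An exact link with spanning trees is classical for Hamiltonian walks on the oriented Manhattan lattice~\cite{Kas}. For the ordinary walk, Duminil-Copin, Kozma and Yadin~\cite{DKY} proved that the holes it leaves are of at most logarithmic size, and we know of no earlier result on its scaling limit. Recent work on the exponent $3/4$, such as~\cite{OAI}, concerns the critical fugacity.

We show that a random walk is hidden in the model. Where two strands of the self-avoiding walk pass the same hexagon, they can be reconnected. If we condition on everything except a sparse set of such places, what remains is a weighted spanning tree of a random planar graph. Our main estimate says that throughout the supercritical phase this graph has small faces. Nothing else about its law is needed, apart from translation invariance, to prove that its random walk converges to Brownian motion.

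Throughout, $\eta:\R\to\C$ denotes whole-plane space-filling $\SLE_8$ from $\infty$ to $\infty$, with $\eta(0)=0$ and $\area(\eta[s,t])=t-s$; see~\cite{HS}. We write $\D_r$ for the open disk of radius $r$ about the origin. When no parametrization is specified, curves are compared in the uniform metric modulo reparametrization. Constants $c,C\in(0,\infty)$ may depend on the weights of the model, but not on the domain.

\subsection{Main results}

Let $\Hex$ be the hexagonal lattice. Its connective constant is $\mu=\sqrt{2+\sqrt2}$~\cite{DCS}. We call its faces \emph{sites} and identify them with the points of the triangular lattice $\Tri=\Z+e^{i\pi/3}\Z$. Let $B(z,r)$ denote a ball for the graph distance $d$ of $\Tri$.

A \emph{domain} $D$ is the set of sites strictly inside a simple circuit $\bd D$ of $\Tri$. Let $a,b$ be the midpoints of two edges of the circuit. A \emph{walk} is a self-avoiding path $\gamma$ of $\Hex$ from $a$ to $b$ inside the circuit. The measure $\P_{D,a,b}$ gives it probability proportional to
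\[ w(\gamma)=\prod_{v\in\gamma}x(v,\gamma), \]
where the product is over vertices. In the usual model the fugacity $x$ is constant and $w(\gamma)=x^{|\gamma|}$. We allow $x(v,\gamma)$ to be any translation invariant function of $v$ and of the set of edges of $\gamma$ within a fixed distance of $v$. This includes stiffness, self-attraction and self-repulsion. We call $x$ \emph{supercritical} if $\min x>1/\mu$.

Colour the sites on the left of $\gamma$ black and those on its right white. A \emph{state} is a translation invariant probability measure on colourings of $\Tri$ which gives no mass to the two constant colourings, and which is a weak limit of mixtures of measures $\P_{D,a,b}$ with $D\supset B(0,N)$, $N\to\infty$.

\begin{theorem}\label{main}
Let $x$ be supercritical; for instance, let $x$ be any constant greater than $1/\mu$.
\begin{enumerate}
\item[(a)] Take $D=B(0,N)$ with arbitrary $a,b$, and move the origin to a uniformly chosen site of $D$. Every subsequential limit as $N\to\infty$ is a state.
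\item[(b)] In every state, the edges between black and white sites almost surely form a single doubly infinite self-avoiding path $\Gamma$.
\item[(c)] Traverse $\Gamma$ at one step per unit time with black on the left, and let $\Gamma(0)$ be a vertex nearest the origin. For almost every ergodic component of every state, there is a deterministic positive definite matrix $A$ such that
\[ \big(n^{-1/2}\,\Gamma(nt)\big)_{t\in\R}\ \longrightarrow\ \big(A\,\eta(t)\big)_{t\in\R} \]
in law, uniformly on compact sets of times. We have $\det A=1/\theta$, where $\theta$ is the number of vertices of $\Gamma$ per unit area. If $x$ and the component are invariant under rotation by $2\pi/3$, then $A=\theta^{-1/2}I$.
\end{enumerate}
\end{theorem}

In particular, the displacement after $n$ steps is of order $n^{1/2}$, and a limit exists without passing to subsequences of scales. The fugacity and the interaction affect this limit only through the matrix $A$.

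The theorem falls short of Smirnov's conjecture in two respects. The conjecture concerns the chordal curve in a bounded domain, whereas we take the infinite-volume limit first. Also, we do not prove that the state is unique, and so we do not exclude a spontaneous breaking of the rotational symmetry when $x$ is constant. For the general fugacities allowed here, which need have no rotational symmetry, a linear map is to be expected.

\subsection{Interacting spanning trees and loop-erased walk}

Let $\Lambda$ be a finite set of edges of $\Z^2$ and let $f:\{0,1\}^\Lambda\to(0,\infty)$ be arbitrary. Give a spanning tree $T$ of a finite connected subgraph $D$ of $\Z^2$ the weight
\[ \prod_{z:\ z+\Lambda\subset D}f\big(T|_{z+\Lambda}\big). \]
A \emph{state} is again a translation invariant weak limit of mixtures of these measures as $D$ exhausts the lattice.

\begin{theorem}\label{trees}
For almost every ergodic component of every state, $T$ is a one-ended spanning tree of $\Z^2$, and there is a deterministic matrix $A$ with $\det A=1$ such that the following hold as $\delta\to0$.
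\begin{enumerate}
\item[(a)] The Peano curve of $\delta T$, parametrized by area, converges in law to $A\eta$.
\item[(b)] For $z\ne z'$, the path in $\delta A^{-1}T$ from $z$ to $z'$ can be coupled with loop-erased random walk from $z$ to $z'$ on $\delta\Z^2$ so that their distance tends to zero in probability. (Endpoints are rounded to vertices.)
\end{enumerate}
If $f$ is sufficiently close to $1$, depending on $\Lambda$, then the state is unique and ergodic. If in addition $\Lambda$ and $f$ are invariant under rotation by $\pi/2$, then $A=I$.
\end{theorem}

Universality theorems of this kind, such as~\cite{GMT} for the height function of interacting dimers, usually require a weak interaction. Our approach is closer to that of Biskup and Spohn~\cite{BS}, who treated certain nonconvex gradient fields as mixtures of Gaussian fields with random conductances and then homogenized.

\subsection{Outline of the paper}

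Section~\ref{Sect2} fixes notation and treats spanning trees of stationary planar networks, using theorems from~\cite{GMS,HS,YY}. The route from loop-erased walk to the tree and its Peano curve is that of~\cite{Sch,LSW}; see also~\cite{BLR} for trees on planar graphs with a uniform crossing estimate. We give proofs because no such estimate is available for our graphs. The first three subsections of Section~\ref{Sect3} establish the main estimate, Proposition~\ref{pieces}. The last two prove Theorems~\ref{main} and~\ref{trees}.

\section{Notation and preliminary results}\label{Sect2}

\subsection{Walks and colourings}

The points $a,b$ divide $\bd D$ into a black part and a white part. Walks correspond bijectively to colourings of $D$ for which each colour is connected in $D\cup\bd D$, using edges on or inside the circuit. We identify a walk with its colouring.

The \emph{ring} of a site is the cycle formed by its six neighbours. If the ring is not monochromatic, its maximal runs of one colour are called \emph{arcs}. A site is \emph{simple} if its ring has one arc of each colour, and it is a \emph{switch} if its ring has two arcs of each colour. Neither notion depends on the colour of the site itself. To \emph{flip} a site is to change its colour. We will use three facts.

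\begin{enumerate}
\item[(C1)] Flipping a simple site of $D$ turns a walk into a walk, since it moves one strand across a hexagon.
\item[(C2)] Suppose that, in the colouring of a walk, a self-avoiding black path from $u$ to $v$ enters and leaves a site $s\in D$ through different arcs. Then $s$ \emph{separates} $u$ from $v$, meaning that $s\notin\{u,v\}$ and every black path from $u$ to $v$ visits $s$. Otherwise a black circuit through $s$ would disconnect two white arcs.
\item[(C3)] In any colouring of $D$, turning a white switch black either merges two black clusters or splits one white cluster in two, but not both. The two cases are the two planar ways of pairing the four strands that leave the hexagon, once $b$ has been joined to $a$ outside the circuit.
\end{enumerate}

\subsection{Spanning trees of stationary planar networks}

A \emph{network} is a graph with positive conductances $c_e$; loops and multiple edges are allowed. The UST of a finite connected network is the spanning tree chosen with probability proportional to $\prod_{e\in T}c_e$. We use the following facts from~\cite{BLPS} and~\cite[Chapters 4 and 10]{LP}. The UST can be generated from loop-erased walks by Wilson's algorithm. The probability of $e\in T$ is $c_e$ times the effective resistance across $e$. On the edges that remain, passing to a connected subgraph increases the UST stochastically, and identifying vertices decreases it. On an infinite recurrent network, the free and wired limits agree and define a spanning tree with trivial tail, again called the UST. If $G$ and its planar dual $G^*$, with $c_{e^*}=1/c_e$, are locally finite and recurrent, then $T^*=\{e^*:e\notin T\}$ is the UST of $G^*$.

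\begin{definition}
A \emph{regular pair} is a random pair $(G,G^*)$ of connected dual plane networks with polygonal edges such that:
\begin{enumerate}
\item[(i)] its law is invariant and ergodic under a lattice of translations;
\item[(ii)] conductances are bounded above and below, and areas of faces are bounded below, by positive constants;
\item[(iii)] the faces of $G$ and $G^*$ that meet a fixed disk have a maximal diameter and a total number of edges with finite moments of all orders.
\end{enumerate}
\end{definition}

By the Borel-Cantelli lemma and the ergodic theorem, almost surely the faces meeting $\D_r$ have diameter $o(r)$, and for large $r$,
\begin{equation}\label{energy}
\sum_{e\cap\D_r\ne\emptyset}(\diam e)^2+\sum_{e^*\cap\D_r\ne\emptyset}(\diam e^*)^2\le Cr^2 .
\end{equation}
The next statement is the translation invariant case of the results in~\cite[Section~1.3]{GMS}.

\begin{theorem}[Gwynne-Miller-Sheffield]\label{GMS}
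Consider a random locally finite plane graph with bounded faces, edges of zero area, and positive edge weights $c_e$, whose law is invariant and ergodic under translations of $\C$. Suppose that the face $F$ containing the origin satisfies
\[ \E\Big[\frac{\diam(F)^2}{\area(F)}\sum_{e\subset\bd F}(c_e+c_e^{-1})\Big]<\infty. \]
Then almost surely the random walk on the faces, which crosses $e$ with probability proportional to $c_e$, is recurrent. Started from $F$ and rescaled, it converges modulo time change to a Brownian motion with a deterministic nondegenerate covariance matrix $\Sigma$.
\end{theorem}

After a uniform shift, this applies to the walks on both members of a regular pair. By translation invariance it holds from every fixed starting vertex. With $\Sigma$ the matrix of $G$, put
\[ A_G=(\det\Sigma)^{-1/4}\,\Sigma^{1/2}. \]
We call $G$ \emph{isotropic} if $A_G=I$. The network $A_G^{-1}G$ is always isotropic.

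Together, $G$ and $G^*$ cut the plane into topological quadrilaterals, which we call \emph{cells}. Each has a vertex of $G$ and a vertex of $G^*$ as opposite corners. Since the UST $T$ and its dual $T^*$ are both connected, a single curve runs between them, with $T$ on its left, and crosses each cell once. This is the \emph{Peano curve} $\Pi$. We let it spend in each cell a time equal to the area of that cell, with $\Pi(0)$ in the cell of the origin. Put $\Pi_\delta(t)=\delta\,\Pi(t/\delta^2)$. In the rescaled network $\delta G$, a point $z\in\C$ will also stand for its cell and for the vertices of that cell.

\begin{theorem}[{Holden-Sun~\cite[Theorem~1.1]{HS}}]\label{HS}
For $G=\Z^2$ with unit conductances, $\Pi_\delta\to\eta$ in law, uniformly on compact sets of times.
\end{theorem}

Realize this convergence almost surely. The cells crossed during $[s,t]$ have total area $t-s+o(1)$ and lie within $o(1)$ of the compact set $\eta[s,t]$, whose area is $t-s$. Hence, for $\Z^2$,
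\begin{equation}\label{times}
\text{the time at which $\Pi_\delta$ visits $z$ converges, locally in measure in $z$, to that for $\eta$.}
\end{equation}
The tree path between two cells lies within $O(\delta)$ of the arc of $\Pi_\delta$ between them. It follows that the subtree of the UST of $\delta\Z^2$ spanned by fixed points $z_1,\dots,z_k$ has tight diameter. To see this, join each $z_i$ to one independent uniform point of $\D_1$, and use~(\ref{times}) and translation invariance.

\subsection{Loop-erased walk on planar networks}

\begin{theorem}[{Yadin-Yehudayoff~\cite[Theorem~1.1]{YY}}]\label{YY}
Let $F$ be a connected, locally finite plane network with straight edges, a vertex at $0$, and finitely many vertices in each compact set. Let $\delta_n\to0$. Suppose that the random walk on $\delta_nF$, started at $0$ and stopped on leaving $\D_1$, converges in law to Brownian motion. Then the loop-erasure of its reversal converges in law to radial $\SLE_2$ from a uniform boundary point.
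\end{theorem}

The loop-erasure of the reversal has the law of the reversed loop-erasure~\cite[Section~7.2]{Law}. We need a version for a sequence of unrelated graphs.

\begin{lemma}\label{sequence}
Let $H_n$ be finite connected plane networks in $\overline{\D_1}$ that have a vertex at $0$, meet the unit circle only at vertices, and have maximal edge diameter tending to zero. If the walk from $0$, stopped on the circle, converges to Brownian motion, then its reversed loop-erasure converges to radial $\SLE_2$ from a uniform boundary point.
\end{lemma}

\begin{proof}
Redrawing edges as nearby polygonal arcs and subdividing them by the series law, we may assume that they are straight. We build networks $F_1\subset F_2\subset\cdots$ with $F_n\subset\overline{\D_{r_n}}$, starting from $F_1=H_1$ and $r_1=1$.

Given $F_n$, surround $\overline{\D_{r_n}}$ by a convex polygonal circuit, and join it radially to the vertices of $F_n$ on $\bd\D_{r_n}$. Choose $r_{n+1}$ so large that the circuit lies in $\D_{r_{n+1}/(n+1)}$ and encloses no vertex of $r_{n+1}H_{n+1}$ except $0$, and no part of an edge not incident to $0$. To obtain $F_{n+1}$, attach to the circuit the part of $r_{n+1}H_{n+1}$ lying outside it, with all conductances multiplied by a small number $\beta$.

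As $\beta\to0$, the inner network acts as a single vertex. Indeed, the walk equilibrates in it before each departure, and the wired UST contains a spanning tree of it with probability tending to one. Thus, once the inner network is collapsed, the stopped walk and the tree branch from $0$ converge in total variation to those of $H_{n+1}$. Choose $\beta$ so that both errors are less than $1/n$. The branch has the law of the loop-erased walk, so the lemma follows from Theorem~\ref{YY} with $F=\bigcup F_n$ and $\delta_n=1/r_n$.
\end{proof}

Subdivide the edges of $\delta G$ where they meet $\bd\D_R$, and identify all vertices outside $\D_R$. Let $T^R_\delta$ be the UST of the resulting network.

\begin{lemma}\label{wired}
Let $(G,G^*)$ be regular with $G$ isotropic, and let $z_1,\dots,z_k\in\D_R$ be distinct. The branches of $T_\delta^R$ from these points to $\bd\D_R$ converge jointly in law as $\delta\to0$. The limit does not depend on $G$. It is an embedded forest in which every $z_i$ is a leaf, and the discrete forests converge to it as embedded graphs.
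\end{lemma}

\begin{proof}
By Theorem~\ref{GMS} and translation invariance, the conditional law given $G$ of the walk on $\delta G$ from $z_i$ converges in probability to that of Brownian motion. Passing to a subsequence, we may assume that it converges almost surely, and fix $G$.

We run Wilson's algorithm and use induction. Let $K_\delta$ be the union of $\bd\D_R$ and the first $i-1$ branches. Assume that the $K_\delta$ are embeddings of one finite graph, converging uniformly to an embedding $K$ that avoids $z_i,\dots,z_k$. Then the $K_\delta$ are uniformly locally connected. Let $\varphi_\delta$ map $\D_R\setminus K_\delta$ conformally onto $\D_1$, sending the next starting vertex to $0$ with positive derivative, and define $\varphi$ likewise for $K$. By the kernel theorem and~\cite[Corollary~2.4]{Pom}, $\varphi_\delta^{-1}\to\varphi^{-1}$ uniformly on $\overline{\D_1}$. By the Beurling estimate, $\diam\varphi_\delta(E)\le C(\diam E)^{1/2}$ for connected $E$, with $C$ independent of $\delta$.

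Couple the next walk so that it converges to a Brownian motion. Immediately after hitting $K$, the Brownian motion makes arbitrarily small loops around the hitting point, and any uniformly close curve does the same at each fixed scale. Such a loop meets the connected set $K_\delta$, and by planarity it does so at a vertex. Hence the walk stopped on $K_\delta$ converges to the Brownian motion stopped on $K$. By the diameter bound, its image under $\varphi_\delta$ converges to Brownian motion in $\D_1$.

Apply Lemma~\ref{sequence} to the image networks and map back. The new branch converges to the image under $\varphi^{-1}$ of radial $\SLE_2$. This is a simple curve, it meets $K$ only at its endpoint, and it almost surely avoids the later $z_j$. The endpoint has a law without atoms, so it is not a vertex of $K$. This completes the induction.
\end{proof}

\subsection{Removing the boundary}

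\begin{lemma}\label{mixing}
Let $(G,G^*)$ be regular and $R\ge100r$. Almost surely, for small $\delta$, the conditional laws given $G$ of $\delta T$ and $T^R_\delta$, restricted to the edges inside $\D_r$, are within $C/\log(R/r)$ in total variation.
\end{lemma}

\begin{proof}
Let $H$ be a finite connected subgraph of the subdivided network that contains all edges meeting $\overline{\D_R}$, and let $\En(h)=\sum_{e\in H}c_e(\nabla_eh)^2$. Fix a vertex $o\in\D_r$. Let $(h_j)$ be an $\En$-orthonormal basis for the functions on $H$ that are harmonic in $\D_R$ and vanish at $o$. Modulo constants, these form the orthogonal complement of the functions vanishing outside $\D_R$. Hence the resistances across $e$ in $H$ and in the wired network differ by $\sum_j(\nabla_eh_j)^2$. By monotone coupling, the total variation distance is at most
\[ S=\sum_j\sum_{e\subset\D_r}c_e(\nabla_eh_j)^2. \]
Let $\chi$ be $1/r$-Lipschitz, equal to $1$ on $\D_r$ and to $0$ off $\D_{2r}$. By~(\ref{energy}), $\En(\chi)\le C$. Harmonicity gives $\En(h_j,\chi^2h_j)=0$, and so
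\[ \En(\chi h_j)=\sum_{e=uv}c_e\,h_j(u)h_j(v)(\nabla_e\chi)^2 . \]
Therefore $S\le C\max_{v\in\D_{3r}}\sum_jh_j(v)^2$. The last sum is the maximum of $h(v)^2$ over $h$ in the span of the $h_j$ with $\En(h)=1$.

Take such an $h$ with $h(v)>0$. By the maximum principle, there are paths from $v$ and from $o$ to the complement of $\D_R$ on which $h\ge h(v)$ and $h\le0$, respectively. For almost every $s\in(4r,R/2)$, the faces of $\delta G^*$ crossed by $\bd\D_s$ form a closed walk in $\delta G$. This walk stays close to the circle and winds around it, so it meets both paths. Thus $h(v)\le\sum|\nabla_eh|$, summed over the $e$ for which $e^*$ meets $\bd\D_s$. Integrate against $ds/s$ and use the Cauchy-Schwarz inequality and~(\ref{energy}) on dyadic annuli. This gives
\[ h(v)\log\frac R{8r}\le\sum_e|\nabla_eh|\,\frac{\diam e^*}{\dist(0,e^*)}\le C\Big(\log\frac Rr\Big)^{1/2}, \]
where the sum is over the $e^*$ meeting $\D_{R/2}\setminus\D_{4r}$. The lemma follows.
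\end{proof}

\begin{proposition}\label{subtrees}
Let $(G,G^*)$ be regular with $G$ isotropic, and let $z_1,\dots,z_k$ be distinct, $k\ge2$. The subtrees spanned by these points in $\delta T$ and in the UST of $\delta\Z^2$ can be coupled so that the following holds with probability tending to one. The $k$ points are leaves of both subtrees, they occur in the same cyclic order around them, and the paths joining corresponding pairs are within $o(1)$ of each other.
\end{proposition}

\begin{proof}
Given $\eps>0$, choose $r$ so that the subtree in $\delta\Z^2$ lies in $\D_{r-1}$ with probability at least $1-\eps$. Choose $R$ so that the bound in Lemma~\ref{mixing} is less than $\eps$ for both networks. Couple each infinite tree with its wired version by that lemma, and couple the two wired versions by Lemma~\ref{wired}. Outside an event of probability $3\eps+o(1)$, the two subtrees are then uniformly close to one embedded tree with leaves $z_i$. The cyclic order is determined by the orientations of the tripods spanned by triples of leaves, and sufficiently close embeddings of a tripod have the same orientation.
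\end{proof}

\subsection{The Peano curve of a regular pair}

\begin{proposition}\label{peano}
For every regular pair, $\Pi_\delta\to A_G\,\eta$ in law, uniformly on compact sets of times.
\end{proposition}

\begin{proof}
We may assume that $G$ is isotropic. Fix $t>0$ and $\eps<1/100$, and choose $r>1$ so that $\eta[-3t,3t]\subset\D_r$ with probability at least $1-\eps$. Let $Z$ consist of the origin and an independent Poisson process of intensity $\lambda$ in $\C$. In this proof, ``with high probability'' refers to letting $\delta\to0$ and then $\lambda\to\infty$.

Each of $\eta$ and $\Pi_\delta$ visits $Z\setminus\{0\}$ at the times of a Poisson process of rate $\lambda$. (For $\Pi_\delta$, identify each cell with its time interval in a measure preserving way.) Each curve induces a cyclic order on $Z\cap\D_{2r}$. Call two points of this set \emph{neighbours} if they are cyclically consecutive and at least one lies in $\D_r$.

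The curve $\eta$ is continuous and tends to infinity in both directions. So with high probability its arcs between neighbours have diameter less than $\eps$. By Theorem~\ref{HS} and~(\ref{times}), the Peano curve of $\delta\Z^2$ can be coupled to induce the same order, with tree paths between neighbours of diameter less than $2\eps$. The cyclic order of leaves around a subtree is their cyclic order along the Peano curve. Hence Proposition~\ref{subtrees}, applied given $Z$, yields a coupling in which, with high probability, $\Pi_\delta$ and $\eta$ induce the same cyclic order, and
\begin{equation}\label{short}
\text{all paths in $\delta T$ between neighbours for $\Pi_\delta$ have diameter less than $3\eps$.}
\end{equation}

The event~(\ref{short}) does not involve the coupling. We may repeat its proof for $G^*$, whose Peano curve is $\Pi$ reversed; normalizing by $A_{G^*}$ only replaces disks by ellipses. So with high probability~(\ref{short}) also holds for $\delta T^*$.

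For neighbours $z,z'$, the two tree paths and the diagonals of the two cells form a Jordan curve of diameter less than $7\eps$. The Peano curve crosses it exactly twice, and both ends of the Peano curve lie outside it. So the arc of $\Pi_\delta$ between $z$ and $z'$ has diameter less than $8\eps$. This arc lies in $\D_{2r}$ and is too small to contain all of $Z\cap\D_{2r}$. It follows that $z$ and $z'$ are consecutive in the linear order in which $\Pi_\delta$ visits the whole of $Z$.

Enumerate $Z$ along each curve by $j\in\Z$, giving the origin the index $0$. With high probability, for all $|j|\le2\lambda t$, each curve visits its $j$th point at a time within $\lambda^{-1/3}$ of $j/\lambda$. If also $\eta[-3t,3t]\subset\D_r$, then induction on $|j|$ shows that the two enumerations agree for these $j$. In that case
\[ \sup_{|s|\le t}|\Pi_\delta(s)-\eta(s)|\le9\eps+\sup\big\{|\eta(s)-\eta(s')|:\ |s|,|s'|\le3t,\ |s-s'|\le5\lambda^{-1/3}\big\}. \]
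The last term tends to zero as $\lambda\to\infty$.
\end{proof}

\section{Proofs of the main results}\label{Sect3}

Until Section~\ref{treesec}, $x$ is supercritical, $y=\min x>1/\mu$, and $\P=\P_{D,a,b}$. The factor that a vertex of $\Hex$ contributes to $w$ is a function of the colours of nearby sites. Fix an integer $\rho\ge10$ larger than the diameter of this set of sites.

\subsection{An estimate for holes}

This subsection adapts the polygon insertion argument of~\cite{DKY}. We need local bounds on the hexagonal lattice, with interactions, so we give the details.

An \emph{island} is a finite connected set $K$ of sites with connected complement. Its boundary is a polygon of $\Hex$, whose length we denote by $|\bd K|$. A \emph{box} of size $M$ is a translate of $\{j+ke^{i\pi/3}:|j|,|k|\le M\}$. Let $Z_M$ be the sum of $y^{|\bd K|}$ over the islands in a box that meet its four sides exactly in their midpoints.

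\begin{lemma}\label{comb}
For all large $M$, $Z_M\ge e^{cM^2}$.
\end{lemma}

\begin{proof}
The midpoints of the vertical edges of $\Hex$ lie on the horizontal rows of $\Tri$. A \emph{bridge} of height $h$ is a self-avoiding path from a given such midpoint to the row $h$ levels higher, which stays between the two rows. It is proved in~\cite[Section~3]{DCS} that the sum of $\mu^{-|\gamma|}$ over these bridges is at least $c/h$.

Give a bridge the weight $y^{|\gamma|}$. Since $|\gamma|\ge h$ and $y\mu>1$, some finite family of bridges of a common height has total weight greater than $1$. Concatenations of $k$ members of this family have exponentially large total weight and only $O(k)$ possible endpoints. So for some $k$, those with one particular endpoint have total weight greater than $1$. Concatenating this last family with its mirror image gives a finite family $\mathcal F$ of bridges, of total weight $\lambda>1$, which all end at one point directly above the start.

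Start $2\lfloor cM\rfloor$ paths from one row, each a concatenation of $\lfloor cM\rfloor$ members of $\mathcal F$. Space them by a constant large enough that they cannot come near one another. The sites between the first and second paths, between the third and fourth, and so on, form the teeth of a comb. Its back is a segment of the row just below. For small $c$ the comb fits in the middle of the box. Join its back to the four midpoints by fixed paths of sites, of total length $O(M)$, that keep away from the teeth and create no hole. Different choices of bridges give different islands, so $Z_M\ge e^{-CM}\lambda^{2\lfloor cM\rfloor^2}$.
\end{proof}

By a \emph{convex set} we mean the set $Q$ of sites in a convex lattice hexagon whose sides are parallel to the edges of $\Tri$ and have length at least $2$. The sites whose rings lie in $Q$ form a connected set $Q^\circ$, and every other site of $Q$ is adjacent to $Q^\circ$. We note that
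\begin{equation}\label{contact}
\text{a black convex set adjacent to a white site contains a simple site.}
\end{equation}
Indeed, a boundary site other than a corner has just two neighbours outside $Q$, and they are adjacent. If no such site has a white neighbour, then some corner has exactly one.

\begin{lemma}\label{insert}
Let $Q\subset D$ be a convex set of diameter at most $j$, and let $V\subset D$. Let $\mathcal K$ be a family of islands, each of which meets $Q$ and has its $\rho$-neighbourhood in $V$. Then
\[ \P\{Q\cup V\text{ is black and $Q$ is adjacent to a white site}\}\le e^{Cj}\Big(\sum_{K\in\mathcal K}y^{|\bd K|}\Big)^{-1}. \]
\end{lemma}

\begin{proof}
Take a walk $\gamma$ in this event and an island $K\in\mathcal K$. By~(\ref{contact}) there is a simple site $s\in Q$, and $d(s,K)\ge\rho$. Go from $s$ through $Q^\circ$ towards $K$ until the first site $z$ with $d(z,K)=3$. Apply~(\ref{contact}) to $B(z,2)$, with $K$ in place of the white sites. This gives $s'\in B(z,2)$ whose ring meets $K$ in one arc. Hence there is a path $\pi$ in $D$ from $s$ to $s'$, of length at most $Cj$, whose intermediate sites are adjacent neither to $K$ nor to a white site. Shortening $\pi$, we may assume that only its consecutive sites are adjacent.

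Make $K$ white, and then make the sites of $\pi$ white in order. Each site before $s'$ is simple when its turn comes. The site $s'$ is then a switch, and flipping it merges $K$ with the other white cluster. By (C3) the result is a walk $\gamma'$. Its edges differ from those of $\gamma\cup\bd K$ in at most $Cj$ places, and $\gamma$ does not interact with $\bd K$. So
\[ w(\gamma')\ge e^{-Cj}\,y^{|\bd K|}\,w(\gamma). \]
The pair $(\gamma',\pi)$ determines $(\gamma,K)$, because $K$ is the white part of $V\setminus\pi$. There are at most $e^{Cj}$ possible paths $\pi$. Summing over $\gamma$ and $K$ completes the proof.
\end{proof}

Call a site $z$ \emph{deep} if $B(z,m)$ is monochromatic, and \emph{shallow} otherwise. The constant $m$ is fixed by the next lemma.

\begin{lemma}\label{holes}
There is an $m$ such that the following hold.
\begin{enumerate}
\item[(a)] Suppose $B(z,\ell+2m)\subset D$. The probability that $z$ is deep, has a shallow neighbour, and is joined by deep sites to a site at distance $\ell$ is at most $Ce^{-c\ell}$.
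\item[(b)] If $B(z,r)\subset D=B(0,N)$, then $B(z,r)$ is monochromatic with probability at most $Ce^{-cr^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two colours are treated alike, so we consider black.

(a) Choose $M$ with $y^2Z_M\ge8$, and put $m=10M+\rho$. Consider the boxes of size $M$ centred on $(2M+2)\Tri$. Two boxes with facing sides are separated by a single line of sites. On the event in question there is a self-avoiding chain of $k=\lceil\ell/(8M)\rceil$ boxes, each facing the next, whose $\rho$-neighbourhoods are black and lie in $D$. We can take the first box inside $Q=B(z,m)$, and there are at most $C4^k$ such chains.

For a fixed chain, choose in each box an island counted by $Z_M$. Join consecutive islands through the site between the facing midpoints. This gives an island whose perimeter is the sum of the $k$ perimeters plus $2(k-1)$, and the total weight of these islands is at least $c8^k$. Since $z$ has a shallow neighbour, $Q$ is adjacent to a white site. Lemma~\ref{insert} bounds the probability by $C4^k8^{-k}$.

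(b) We may assume that $r$ is large. For $r\le j\le2N$, the set $Q_j=B(z,j)\cap D$ is convex, with sides of length at least $r$, and it contains a ball of radius $\lfloor j/2\rfloor$. Every site of $Q_{j+1}\setminus Q_j$ is adjacent to $Q_j$, and $Q_{2N}=D$ is adjacent to a white site of $\bd D$. So if $Q_r$ is black, then some $Q_j$ is black and adjacent to a white site. Apply Lemma~\ref{insert} with $Q=V=Q_j$ and the islands in a box of size $\lfloor cj\rfloor$. By Lemma~\ref{comb}, the probability is at most $\sum_{j\ge r}e^{Cj-cj^2}$.
\end{proof}

\subsection{Creating a switch}

Two strands can run side by side for a long distance without sharing a switch, and other strands may be packed tightly around them. The following deterministic lemma shows that a local change nevertheless produces a switch between them.

\begin{lemma}\label{switch}
Consider a walk, a ball $W=B(z,r)\subset D$ with $r>10$, and black sites $u,v\notin W$. Suppose that $B(z,r-10)$ contains a white site and meets every black path from $u$ to $v$. Then some sequence of flips of simple sites of $W$ produces a black switch in $W$ that separates $u$ from $v$.
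\end{lemma}

\begin{proof}
As long as $W$ contains a black simple site, make one such site white. This process ends. By (C1) we still have a walk, and the hypotheses still hold.

Call a black site \emph{full} if its ring is black. A black site of $W$ with four consecutive black neighbours is now full, since otherwise it would be simple. No two adjacent sites of $W$ are both full. If they were, their common neighbours in $W$ would be full too, and this would spread from triangle to triangle through $W$, which contains a white site.

Consider the triangles of $\Tri$ with three black corners, and group them into clusters connected through common edges. We claim that a cluster with a corner in $B(z,r-10)$ has diameter at most $2$ in its own graph metric. This is clear if it has one or two triangles. Otherwise it contains three consecutive triangles around a site $t\in B(z,r-8)$. Then $t$ is full, and the cluster contains all six triangles at $t$. A further triangle adjacent to these six would make a neighbour of $t$ full. This proves the claim.

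Let $\pi$ be a shortest black path from $u$ to $v$. Take consecutive sites $p_0,p_1,p_2,p_3$ of $\pi$ with $p_1\in B(z,r-10)$. If neither $p_1$ nor $p_2$ were entered and left through different arcs, the three edges would lie in one cluster of black triangles, and $\pi$ could be shortened. So one of these two sites, call it $s_0$, is entered and left through different arcs. By (C2) it separates $u$ from $v$. If it is a switch we are done. Otherwise the colours on its ring alternate.

Let $s_1,s_2,s_3$ be the next sites of $\pi$. If the ring of $s_i$ alternates, then both common neighbours of $s_i$ and $s_{i+1}$ are white. So $\{s_i\}$ is a whole arc in the ring of $s_{i+1}$, and $s_{i+1}$ is also entered and left through different arcs. We are therefore done unless the rings of $s_0,\dots,s_3$ all alternate.

In that case let $q$ be the white site between $s_0$ and $s_2$ on the ring of $s_1$. Write the ring of $q$ as
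\[ t,\ s_0,\ s_1,\ s_2,\ t',\ q'. \]
The sites $t$ and $t'$ are black, by alternation at $s_0$ and $s_2$. Since the white sites are connected, $q'$ is white. Thus $q$ is simple. Moreover $t'\ne s_3$, because the ring of $t'$ contains the adjacent white sites $q$ and $q'$. Now make $q$ black. The ring of $s_2$ then has exactly two black arcs, $\{s_1,q,t'\}$ and $\{s_3\}$. So $s_2$ is a switch, and by (C2) it separates $u$ from $v$.
\end{proof}

\subsection{The main estimate}

Give the sites independent uniform labels in $[0,1]$, independent of the walk. A site $s$ is \emph{marked} if its label is the smallest in $B(s,\rho)$. Distinct marked sites are more than $\rho$ apart. A marked switch in $D$ is called \emph{active}. The \emph{pieces} are the monochromatic clusters that remain when all active sites are removed.

The next proof uses local resampling, in the spirit of Kesten's pattern theorem~\cite{Kes}. A positive density of switches would not suffice, because we need switches that separate two prescribed sites.

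\begin{proposition}\label{pieces}
Suppose $B(u,4L)\subset D$. The probability that $u$ has a neighbour of the other colour and belongs to a piece that reaches distance $L$ from $u$ is at most $Ce^{-c\sqrt L}$.
\end{proposition}

\begin{proof}
We may assume that $u$ is black and that $L$ is large. Put $\ell=\lfloor\sqrt L\rfloor$. Since $u$ is shallow, every cluster of deep sites that meets $B(u,2L)$ contains a site of $B(u,2L)$ with a shallow neighbour. By Lemma~\ref{holes}(a), after discarding an event of probability $CL^2e^{-c\ell}$, we may assume that all such clusters have diameter at most $2\ell$.

Take a site of the piece at distance $L$ from $u$. There is a white site within distance $2\ell+m+1$ of it. Follow a geodesic to a nearest white site, and let $v$ be the last black site on the way. The earlier sites of the geodesic are full, and so inactive. Thus $v$ has a white neighbour, $L/2\le d(u,v)\le2L$, and
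\begin{equation}\label{nocut}
\text{no active site separates $u$ from $v$.}
\end{equation}

Put $r=2m+20$. Call $z$ a \emph{gate} if $B(z,r)$, $u$ and $v$ satisfy the hypotheses of Lemma~\ref{switch}. We claim that $B(u,L)$ contains at least $c\sqrt L$ gates.

Let $\mathcal B$ be the closed Jordan region inside the circuit $\bd D$ and to the left of $\gamma$. Let $p_u$ and $p_v$ be midpoints of edges of $\gamma$ on the hexagons $u$ and $v$. They divide $\bd\mathcal B$ into closed arcs $J_1$ and $J_2$. Put
\[ F_i=\{p\in\mathcal B:\ \dist(p,J_i)=\dist(p,\bd\mathcal B)\},\qquad i=1,2. \]
These closed sets cover $\mathcal B$. Each is connected, since with any point $p$ the set $F_i$ contains a shortest segment from $p$ to $J_i$. A closed disk is unicoherent, so $F_1\cap F_2$ is connected. It contains $p_u$ and $p_v$, and therefore the hexagons that meet it include a path of sites from $u$ to distance $L/4$. Deep clusters have diameter at most $2\ell$, so this path contains at least $cL/\ell$ shallow sites farther than $r$ from $u$ and $v$.

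Let $z$ be one of them, and let $p\in F_1\cap F_2$ lie in its hexagon. Then $B(z,m)$ contains both colours, and $p$ is joined to each of $J_1$ and $J_2$ by a segment in $\mathcal B$ of length at most $m+1$. Every black path from $u$ to $v$ must meet one of these segments. Hence $z$ is a gate, and the claim follows.

Some coset of $(2r+3\rho)\Tri$ contains a fixed fraction of these gates. There are $O(1)$ cosets and $O(L^2)$ choices of $v$. So it suffices to prove the following for a fixed $v$ and a fixed coset: the probability that the coset contains at least $k$ gates in $B(u,L)$ and that~(\ref{nocut}) holds is at most $e^{-ck}$.

Call the balls $B(z,r)$ \emph{windows}, where $z$ ranges over the points of the coset in $B(u,L)$ for which $u,v\notin B(z,r)$. Say that two walks are equivalent if one is obtained from the other by flips of simple sites in windows. Distinct windows are at least $3\rho$ apart. So each equivalence class is a product of sets of patterns, one set for each window, and the weight factorizes. Conditionally on the class, the patterns are independent, and each possible pattern has probability at least $c$.

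Condition on a class that contains a walk with $k$ gates in the coset. For each of these gates $z$, Lemma~\ref{switch} gives a possible pattern in $B(z,r)$ with a black switch $s_z$ that separates $u$ from $v$. Flips in other windows do not affect this separation. Indeed, a black path through a simple site can be diverted along the black arc of its ring, and that arc does not contain $s_z$. Finally, the sites $s_z$ are marked independently, each with probability $1/|B(0,\rho)|$. Thus each gate independently has probability at least $c$ of violating~(\ref{nocut}). This gives the bound $(1-c)^k$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{mainsec}

A limit as in (a) is translation invariant, because the balls $B(0,N)$ have negligible boundary. By Lemma~\ref{holes}(b), it makes $B(0,r)$ monochromatic with probability at most $Ce^{-cr^2}$. This proves (a).

Now fix a state and add independent labels. Let the \emph{environment} $\omega$ consist of the labels, the set of active sites, and the colours of the inactive sites.

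\medskip\noindent\emph{The pieces are small.}
The event in Proposition~\ref{pieces} is local, so the bound holds in the state. The colouring is not constant, so every piece is adjacent to a site of the other colour or to an active site. In the second case it contains a whole arc of the ring of that site. In both cases it contains a site with a neighbour of the other colour. Summing the bound over the position of this site gives
\begin{equation}\label{tail}
\P\{\text{a piece of diameter at least $L$ meets }B(0,10L)\}\le Ce^{-c\sqrt L}.
\end{equation}
In particular, all pieces are finite. There is no finite cluster of either colour, since this too is excluded by local events. It follows that every piece is adjacent to an active site. It also follows that every piece is an island, since a hole would contain a site of the other colour.

\medskip\noindent\emph{The networks.}
Let $G$ have the black pieces as vertices. For each active site $s$, let it have an edge joining the pieces that contain the two black arcs of the ring of $s$. Define $G^*$ in the same way from the white pieces. Let $c_s$ be the factor by which the product of the fugacities changes when $s$ is turned from white to black. No fugacity depends on two marked sites, so $c_s$ is a local function of $\omega$, bounded above and below. Give the edge $s$ conductance $c_s$ in $G$ and $1/c_s$ in $G^*$.

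To draw these graphs, place in each active hexagon two chords that cross once, one joining its black arcs and one joining its white arcs. In each piece, join a base point to the adjacent chord ends by disjoint polygonal arcs, using a translation invariant rule.

The graph $G^*$ cuts each white piece into sectors and each active hexagon into two halves. Every sector and every half borders exactly one black piece, and adjacent ones border the same piece. Hence each face of $G^*$ contains exactly one black piece, and lies in the union of that piece with the adjacent white pieces and active hexagons. The same holds with the colours exchanged. So each of $G$ and $G^*$ is the adjacency graph of the faces of the other; in particular, both are connected.

An ergodic component of the state remains ergodic when independent labels are added. By~(\ref{tail}), $(G,G^*)$ is therefore a regular pair under almost every component. In particular, both networks are almost surely recurrent.

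\medskip\noindent\emph{The tree.}
Let $T$ be the set of black active sites, viewed as edges of $G$. We claim that, given $\omega$, it is the UST of $G$.

First consider a finite domain, where the same definition gives a finite network $G_D$. Flipping active sites does not change $\omega$, because their rings contain no marked site. The black sites are connected exactly when $T$ is a connected spanning subgraph of $G_D$. A cycle in $T$ would disconnect the two white arcs at any of its switches. So every walk with environment $\omega$ gives a spanning tree. Conversely, all spanning trees have the same number of edges. By (C3) they all give the same difference between the numbers of black and white clusters, and this difference is zero for a walk. So every spanning tree gives a walk. The weight of this walk is proportional to $\prod_{s\in T}c_s$. Thus, given $\omega$, the set $T$ is exactly the UST of $G_D$.

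Let $F$ be a finite set of edges in a finite connected subgraph $H$ of $G_D$. By monotonicity, $\P\{F\subset T\mid\omega\}$ lies between the corresponding probabilities for the wired and free trees of $H$. On the event that $H$ and its incident edges are determined by $\omega$ in a fixed ball, these two bounds are local functions of $\omega$. Integrated against nonnegative local functions of $\omega$, the inequalities survive mixing and passage to the limit. Since pieces are finite, they hold in the state for every finite connected $H\subset G$. Let $H\uparrow G$. By recurrence the two bounds have the same limit, which proves the claim.

The claim also holds under almost every ergodic component. Indeed, an invariant event of the colouring agrees almost surely with a tail event. By tail triviality of the UST, it has conditional probability $0$ or $1$ given $\omega$. So the component is a function of $\omega$, and conditioning on it does not change the law of $T$ given $\omega$.

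\medskip\noindent\emph{The curve.}
Both $T$ and $T^*$ are connected, so the black sites form one infinite cluster, and so do the white sites. This proves (b).

Each cell contains exactly one maximal stretch of $\Gamma$ between active hexagons. The path $\Gamma$ passes from one stretch to the next along an active hexagon, crossing neither $T$ nor $T^*$. Thus $\Gamma$ is the Peano curve of $T$. By Proposition~\ref{peano}, under almost every component it converges to $A_G\eta$ when parametrized by area.

It remains to change time. Let $a_j$ be the area of the $j$th cell along $\Gamma$, and let $l_j$ be the number of vertices of $\Gamma$ in it. The map sending each cell to the next is a bijection that commutes with translations. By mass transport, it preserves the law of the configuration seen from a typical cell. Under this law $(a_j,l_j)_{j\in\Z}$ is stationary, with finite positive means whose ratio is $\E[l_0]/\E[a_0]=\theta$. The limits in Birkhoff's theorem are translation invariant functions of the configuration, and hence constant. So almost surely the area time elapsed after $nt$ steps is $nt/\theta+o(n)$, uniformly for bounded $t$. This proves the convergence in (c), with $A=\theta^{-1/2}A_G$.

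Finally, suppose that $x$ and the component are invariant under rotation by $2\pi/3$. Then so is the joint law of the pieces and conductances, and hence so is $\Sigma$, which does not depend on the drawing rule. This forces $A_G=I$. \qed

\subsection{Proof of Theorem~\ref{trees}}\label{treesec}

For $t,s\in\{0,1\}$, let $k(t,s)=1$ if $t=s$ and $k(t,s)=\eps$ otherwise, where $0<\eps<1$. The matrix $k^{\otimes\Lambda}$ is invertible and tends to the identity as $\eps\to0$. So for small $\eps$ we can write
\begin{equation}\label{mixture}
f(t)=\sum_{s\in\{0,1\}^\Lambda}g(s)\prod_{e\in\Lambda}k(t_e,s_e)\qquad\text{with } g>0.
\end{equation}
Use this at every $z$ to introduce a variable $s_z\in\{0,1\}^\Lambda$. Given $T$, the $s_z$ are independent, and the law of $s_z$ depends only on $T|_{z+\Lambda}$. So $s$ is a local function of $T$ and of independent labels. Given $s$, the weight of $T$ is a product over edges. Thus $T$ is the UST for conductances $c_e(s)\in[\eps^{|\Lambda|},\eps^{-|\Lambda|}]$ that depend locally on $s$.

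The arguments of Section~\ref{mainsec}, with $\omega=s$, carry this description to almost every ergodic component of a state. With these conductances, $\Z^2$ and its dual form a regular pair. Since $T$ and $T^*$ are connected, $T$ has one end. Parts (a) and (b) now follow from Propositions~\ref{peano} and~\ref{subtrees}.

For uniqueness, take $\eps=1-\beta$ with $\beta$ small, depending only on $\Lambda$. The function $g$ in~(\ref{mixture}) is a positive constant when $f=1$, so it is positive when $f$ is close enough to $1$. All conductances now satisfy $c_e=1+O(\beta)$.

For any such conductances, the transfer current theorem~\cite[Chapter~4]{LP} says that the events $e\in T$ and $e'\in T$, for $e\ne e'$, have covariance $-c_ec_{e'}Y(e,e')^2$, where
\[ Y=\sum_{j\ge0}\big(P(1-c)\big)^jP \]
and $P$ is the orthogonal projection onto gradients in $\ell^2$ of the edges. The kernel of $P$ consists of second differences of the potential kernel. So $P$ is a Calder\'on-Zygmund operator, and it is bounded on $\ell^2(W)$ for every Muckenhoupt $A_2$ weight $W$, with a norm controlled by the $A_2$ constant~\cite[Chapter~V]{Ste}. The weights
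\[ W(\cdot)=\Big(\frac{1+|\cdot-e|}{1+|\cdot-e'|}\Big)^{3/2} \]
are quotients of $A_1$ weights and have uniformly bounded $A_2$ constants. For small $\beta$, the series for $Y$ is therefore bounded on $\ell^2(W)$. Applying it to the indicator of $e$ gives
\begin{equation}\label{decay}
Y(e,e')^2\le C\,W(e)/W(e')=C(1+|e-e'|)^{-3}.
\end{equation}

Consider two values of $s_z$, with the other variables fixed, and let $c,c'$ be the resulting conductances. Up to a factor depending only on the two values, the ratio of their conditional probabilities is a ratio of spanning tree partition functions, namely
\[ \exp\int_0^1\sum_{e\in z+\Lambda}\log(c'_e/c_e)\ \P_{c^{1-t}(c')^t}\{e\in T\}\,dt. \]
The free and wired edge probabilities converge monotonically to the same limit. By Dini's theorem the convergence is uniform in the conductances, and the limit is continuous. So in every state, $s$ is a Gibbs measure for the same continuous specification.

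The derivative of $\P\{e\in T\}$ with respect to $\log c_{e'}$ is the covariance of the two edges. By~(\ref{decay}), changing $s_{z'}$ alters the conditional law of $s_z$ by at most $C\beta^2(1+|z-z'|)^{-3}$ in total variation. For small $\beta$ these numbers have sum less than $1$. By Dobrushin's theorem~\cite[Chapter~8]{Geo}, the law of $s$ is unique and ergodic. The same then holds for $T$, whose invariant events are determined by $s$. If $\Lambda$ and $f$ are invariant under rotation by $\pi/2$, then so is the law of the conductances. Hence $\Sigma$ is scalar and $A=I$. \qed

\end{document}
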